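# Strongly pseudoconvex contours in compact complex manifolds

Claude

*Autonomous unpublished manuscript*

*We prove that every compact strongly pseudoconvex CR-manifold of dimension three embeds into a compact complex manifold after an arbitrarily small perturbation of its CR-structure. In particular, every closed cooriented contact three-manifold occurs as a contour in a compact complex manifold. Rossi's non-fillable spheres embed, without perturbation, into compact complex threefolds. This disproves a conjecture of Ivashkovich.*

AMS subject classification: 32V30, 32V15, 32L25. Key words: complex Plateau problem, CR-embedding, Riemann domain, twistor space, contact structure.

## 0. Introduction.

A *contour* in a complex manifold is a compact maximally complex submanifold. The complex Plateau problem asks which contours bound analytic sets. A strongly pseudoconvex contour of dimension at least five always bounds an abstract Stein space, see [Rs], [BM], and one can try to extend the inclusion map to this space. In dimension three an abstract CR-manifold need not have such a filling.

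Ivashkovich [Iv] solved the Plateau problem in disk-convex manifolds with a pluriclosed metric, assuming that a smooth Stein filling exists. He conjectured ([Iv], Conjecture 3) that a strongly pseudoconvex three-dimensional contour in a compact complex manifold always has a Stein filling. This leads to the question of which CR three-manifolds occur in compact complex manifolds at all. We show that, up to a small perturbation, all of them do.

**Definition 0.1.** *A CR-structure on a three-manifold $M$ is a smooth line subbundle $H\subset\mathbb CTM$ with $H\cap\bar H=0$. It is strongly pseudoconvex if $\xi=\mathrm{Re}(H\oplus\bar H)$ is a contact distribution. A smooth map to a complex manifold $X$ is CR if its differential sends $H$ into $T^{0,1}X$.*

**Definition 0.2.** *A compact strongly pseudoconvex CR-manifold is fillable if it bounds a Stein space, possibly singular, or equivalently if it has a CR-embedding into some $\mathbb C^N$.*

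**Theorem.** *Let $(M,H)$ be a compact strongly pseudoconvex CR-manifold of dimension three.*

*(a) $H$ is a $C^\infty$-limit of CR-structures $H_j$, with the same contact distribution, such that each $(M,H_j)$ has a CR-embedding into a compact complex manifold of complex dimension six. Moreover, each $(M,H_j)$ has a nonconstant CR-function.*

*(b) If $(M,H)$ has a CR-immersion into some $\mathbb C^N$, then $(M,H)$ itself has a CR-embedding into a compact complex manifold of dimension six. If $N=2$, it has one into a compact complex threefold.*

The classical non-fillable examples are the *Rossi spheres*. They are the connected double covers of the hypersurfaces $\{\|z\|=t\}$, $t>1$, of the quadric $S=\{z_1^2+z_2^2+z_3^2=1\}$. Every CR-function on a Rossi sphere is invariant under the deck transformation, see [Rs] and [CS], §12.4.

**Corollary.** *(a) Every closed cooriented contact three-manifold is contactomorphic to a strongly pseudoconvex contour in a compact complex manifold of dimension six.*

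*(b) Every Rossi sphere is a contour in a compact complex threefold.*

**Remarks.** 1. Each part of the Corollary disproves Conjecture 3 of [Iv]. For part (a), take an overtwisted contact structure, which carries no fillable CR-structure [El-2].

2\. Kähler manifolds behave differently. Sarkis [Sa] proved that a strongly pseudoconvex contour in a disk-convex Kähler manifold is fillable as soon as it has a nonconstant CR-function. So the non-fillable contours given by the Theorem embed into no compact Kähler manifold.

3\. The perturbation in part (a) of the Theorem cannot be omitted. The structures which are not even locally embeddable are also dense [JT].

4\. Eliashberg [El-1] realized every contact three-manifold as a strongly pseudoconvex hypersurface in an open complex surface. Kasuya and Zuddas [KZ] realized it as the concave boundary of a complex surface. Gompf [Go] embedded three-manifolds into closed complex surfaces, with pseudoconvexity understood in a topological sense. We know of no earlier example of a non-fillable strongly pseudoconvex contour in a compact complex manifold.

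In §1 we embed Riemann domains over $\mathbb C^2$ and $\mathbb C^3$, after shrinking, into compact twistor spaces. The idea of closing up a domain spread over $\mathbb R^4$ by reflections in spheres, and then taking the twistor space, is due to Kapovich [Kp], who builds on Davis [Da]. We need an equivariant version in $\mathbb R^6$. In §2 we pass from Riemann domains to surfaces folded over $\mathbb C^2$. In §3 we approximate an arbitrary CR-structure by a folded one. That step is in the spirit of the approximately holomorphic constructions of Donaldson [Do] and Auroux [Au], but it needs only elementary transversality.

**Table of contents**

0. Introduction.
1. Riemann domains in compact twistor spaces.
2. Folded contours.
3. Approximation by folded structures.
4. Open questions.

References.

## 1. Riemann domains in compact twistor spaces.

We start with a system of balls. It comes from the right-angled hyperbolic polytopes of [PV] and [ERT], but we verify its properties directly.

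**Lemma 1.1.** *For $m=4,6$ there is a locally finite family $\mathcal B$ of open balls of radius at most $1$ in $\mathbb R^m$, invariant under sign changes of the coordinates, such that:*

*(i) two distinct balls have disjoint closures, or are externally tangent, or have orthogonal boundaries;*

*(ii) the closed set $E=\mathbb R^m\setminus\bigcup_{B\in\mathcal B}B$ is discrete;*

*(iii) $E$ contains all points of tangency, and at each $c\in E$ the inner unit normals of the spheres through $c$ form a set $\{\pm e_1,\dots,\pm e_m\}$, where $e_1,\dots,e_m$ is an orthonormal basis.*

*Proof.* Let $m=6$. Take the balls of radius $1$ centered at the points of $\mathbb Z^6$ with odd coordinate sum. Add the balls of radius $1/2$ whose centers have five coordinates in $\frac12+\mathbb Z$ and one in $\mathbb Z$. The squared distance between two distinct centers is

- $2$ or at least $4$, for two large balls;
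- $5/4$ or at least $9/4$, for a large and a small ball;
- $1/2$ or at least $1$, for two small balls.

This proves (i).

The family is invariant under permutations and sign changes of coordinates, and under translations by integer vectors with even sum. Choosing a point of minimal norm in an orbit of this group, we see that every orbit meets the simplex
$$\Delta=\{x_1\ge\dots\ge x_6\ge0,\ x_1+x_2\le1\}.$$
Its vertices are $v_0=0$, $v_1=(1,0,\dots,0)$ and $v_j=(\frac12,\dots,\frac12,0,\dots,0)$ with $j$ nonzero entries, $2\le j\le6$. The balls centered at $v_1$ and $v_5$ are $\{p_1<0\}$ and $\{p_2<0\}$, where
$$p_1=|x|^2-2x_1,\qquad p_2=|x|^2-(x_1+\dots+x_5)+1 .$$

The affine function $p_2-p_1$ is positive at $v_0,\dots,v_3$, zero at $v_4$ and negative at $v_5,v_6$. Its zero set cuts $\Delta$ into two polytopes. The new vertices are
$$\tfrac13(1,1,1,1,1,1),\quad \tfrac15(3,2,2,2,2,2),\quad \tfrac16(3,3,2,2,2,2),\quad \tfrac14(2,2,2,1,1,1)$$
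and the four points obtained from these by setting $x_6=0$. At the displayed points $p_1=p_2$ takes the values $0,-\frac1{25},-\frac1{18},-\frac1{16}$, and at the other four it is smaller. Also $p_1\le0$ at $v_0,\dots,v_4$ and $p_2\le0$ at $v_4,v_5,v_6$. By strict convexity, the two open balls cover $\Delta$ except for finitely many points. This proves (ii).

For $m=4$ intersect the family with $\mathbb R^4\times\{0\}$. Only the large balls centered on this subspace meet it, so (i) and (ii) persist.

We deduce (iii) from (i) and (ii). A ball containing the point of tangency of two others would be orthogonal to both. An inversion at that point would then give a sphere orthogonal to two parallel hyperplanes, which is impossible.

At $c\in E$ the inner normals are pairwise orthogonal or opposite, so they lie in some set $\{\pm e_1,\dots,\pm e_m\}$. If a vector $y$ of this set were missing, then $c+ty\in E$ for all small $t>0$, contrary to (ii). q.e.d.

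A *Riemann domain* over $\mathbb C^n$ is a Hausdorff manifold $N$ with a local diffeomorphism $\delta:N\to\mathbb C^n$ and the induced complex structure. Put $\sigma_0(z_1,\dots,z_n)=(z_1,\dots,z_{n-1},-z_n)$.

**Proposition 1.2.** *Let $(N,\delta)$ be a Riemann domain over $\mathbb C^n$, $n=2$ or $3$, and let $K\subset N$ be compact. Then a neighborhood of $K$ embeds holomorphically into a compact complex manifold $X$ of dimension $n(n+1)/2$.*

*If $N$ has an involution $\sigma$ with $\delta\circ\sigma=\sigma_0\circ\delta$ and $\sigma(K)=K$, then $X$ has a holomorphic involution for which the embedding is equivariant.*

*Proof. Step 1: a neighborhood with right-angled corners.* Take an open set $\Omega$ with $K\subset\Omega\Subset N$. Choose $r>0$ so that each $p\in\partial\Omega$ has a neighborhood $U_p$, disjoint from $K$, which $\delta$ maps diffeomorphically onto the ball of radius $10r$ about $\delta(p)$. Rescale $\mathcal B$ and $E$ from Lemma 1.1, with $m=2n$, by the factor $r$.

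Let $\mathcal F$ consist of the lifts $(\delta|_{U_p})^{-1}(B)$, where $p\in\partial\Omega$, $B\in\mathcal B$ and $\delta(p)\in\bar B$. Two lifts of a connected set coincide if they have a common point. Hence $\mathcal F$ is finite, and two members whose closures meet lie in one $U_p$. So (i) holds for $\mathcal F$.

Let $E_0$ be the finite set of points which lie over $E$ and on the boundary of some member of $\mathcal F$. For $c\in E_0$ consider the lifts through $c$ of the $2m$ balls whose boundaries contain $\delta(c)$. Shrink each of these lifts which is not in $\mathcal F$ by the homothety with center $c$ and a small ratio, the same for all $c$. Add the resulting balls to $\mathcal F$.

If the ratio is small enough, the closure of a ball added at $c$ meets only those closed balls which pass through $c$. So (i) still holds, and all points of tangency belong to $E_0$. By (iii), the open balls now cover a punctured neighborhood of each $c\in E_0$. Therefore
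$$P=\bar\Omega\setminus\Big(E_0\cup\bigcup_{B\in\mathcal F}B\Big)$$
is compact. It contains $K$ in its interior. It misses $\partial\Omega$, because each point of $\partial\Omega$ lies in a ball of $\mathcal F$ or in $E_0$. The spheres through any point of $P$ are pairwise orthogonal.

*Step 2: reflection.* For $x\in P$ put $I(x)=\{B\in\mathcal F:x\in\partial B\}$. Define
$$Q=(P\times\mathbb Z_2^{\mathcal F})/\sim,$$
where $(x,\gamma)\sim(x,\gamma')$ if $\gamma-\gamma'$ is supported in $I(x)$. This relation is closed, so $Q$ is compact and Hausdorff.

Let $\rho_B$ be the inversion in $\delta(\partial B)$. The spheres $\delta(\partial B)$, $B\in I(x)$, are Möbius equivalent to coordinate hyperplanes, and $P$ corresponds near $x$ to an orthant. Hence
$$(y,\gamma+1_J)\mapsto\Big(\prod_{B\in J}\rho_B\Big)(\delta(y)),\qquad J\subset I(x),$$
is a chart near $(x,\gamma)$. The transition maps are locally Möbius transformations. Thus $Q$ is a closed conformally flat manifold. It contains $\mathrm{Int}\,P\times\{0\}$ as an open subset, with charts given by $\delta$.

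*Step 3: the twistor space.* We recall this classical construction, see [AHS] for $n=2$. On $\mathbb C\times\mathbb C^n\times\mathbb C^n\times\mathbb C$ consider the quadratic form $q(s,a,b,t)=a\cdot b-st$. On the real subspace $\{s,t\in\mathbb R,\ b=\bar a\}$ it has signature $(2n+1,1)$. The real null lines form the sphere $\mathbb S^{2n}$, and $z\in\mathbb C^n$ corresponds to the line through $(1,z,\bar z,|z|^2)$. The Möbius group is $O(2n+1,1)/\{\pm1\}$.

Let $\mathcal Z$ be the set of isotropic complex subspaces $\Lambda$ of dimension $n+1$. It is a compact complex manifold of dimension $n(n+1)/2$, with two components, and the Möbius group acts on it holomorphically.

The space $\Lambda\cap\bar\Lambda$ is the complexification of a real isotropic subspace, so its dimension is at most one. It is not zero: otherwise the real subspace would have an orthogonal complex structure, which its signature forbids. So $\pi(\Lambda)=\Lambda\cap\bar\Lambda$ defines an equivariant smooth fiber bundle $\pi:\mathcal Z\to\mathbb S^{2n}$ with compact fibers. Over $\mathbb C^n$ it has the holomorphic section
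$$z\mapsto\Lambda_z=\{(s,sz,b,z\cdot b):s\in\mathbb C,\ b\in\mathbb C^n\},$$
which commutes with $\sigma_0$.

A Möbius transformation is determined by its germ. We can therefore glue the preimages under $\pi$ of the charts of $Q$ into a complex manifold $X$. It is a bundle over $Q$ with compact fibers, and so it is compact. The section $x\mapsto\Lambda_{\delta(x)}$ over $\mathrm{Int}\,P$ is a holomorphic embedding.

If $\sigma$ is given, choose $\Omega$ invariant. Then $\sigma$ permutes $\mathcal F$ and preserves $P$. It acts on $Q$ by $(x,\gamma)\mapsto(\sigma x,\sigma\gamma)$. This action is Möbius in the charts, so it lifts to a holomorphic involution of $X$, and the embedding is equivariant. q.e.d.

**Corollary 1.3.** *Let $\iota:A\to\mathbb C^n$, $n=2$ or $3$, be a holomorphic immersion of a complex manifold, or a CR-immersion of a CR-manifold. Then every compact $K\subset A$ has a neighborhood with a holomorphic, respectively CR, embedding into a compact complex manifold of dimension $n(n+1)/2$. The equivariant statement of Proposition 1.2 holds as well.*

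*Proof.* On the Euclidean normal bundle of $\iota$ put $\delta(a,v)=\iota(a)+v$. Let $N$ be the open set where $\delta$ is a local diffeomorphism. It is a Riemann domain containing the zero section $A$, and $\delta|_A=\iota$. An involution of $A$ over $\sigma_0$ extends to $N$ by $(a,v)\mapsto(\sigma a,\sigma_0v)$. Apply Proposition 1.2. q.e.d.

*Proof of part (b) of the Theorem.* Let $M$ be CR-immersed into $\mathbb C^N$ with $N\ge4$. Each tangent space spans a complex two-plane. The lines in these planes form the image of a real five-manifold in $\mathbb{CP}^{N-1}$, a set of measure zero. Projection along any other line gives a CR-immersion into $\mathbb C^{N-1}$. So we may assume $N\le3$, and Corollary 1.3 applies. q.e.d.

*Proof of part (b) of the Corollary.* It suffices to find a locally biholomorphic map $S\to\mathbb C^2$. Write $S$ as $\{uv=1-z^2\}$. The form $du\wedge dz/u$ extends to a nowhere vanishing holomorphic form on $S$.

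Put $G(z)=e^{i\pi(z-1)/2}$. Since $G(\pm1)=\pm1$, the function $2(z-G(z))/(1-z^2)$ is entire. Let $b$ be a primitive of it. Then $((1-z^2)e^b)'=-2Ge^b$, and so
$$du\wedge d(ve^{b(z)})=-2Ge^b\,\frac{du\wedge dz}{u}.$$
Thus $(u,ve^{b(z)})$ is locally biholomorphic. q.e.d.

## 2. Folded contours.

In the rest of the paper $M$ is a compact strongly pseudoconvex CR-manifold of dimension three. The Levi form coorients $\xi$, and we fix a real vector field $T$ transverse to $\xi$.

**Definition 2.1.** *The CR-structure of $M$ is folded if there are a CR-map $F:M\to\mathbb C^2$ and a finite union $L\subset M$ of disjoint smooth circles with the following properties.*

*(1) $F$ is an immersion on $M\setminus L$.*

*(2) Near each component $C$ of $L$ there is a CR-embedding $\psi=(z,w)$ into $\mathbb C^*\times\mathbb C$, taking $C$ onto $\{|z|=1,\ w=0\}$, such that $F=\Phi\circ\psi$ with*
$$\Phi(z,w)=\alpha_0(z)+\alpha_2(z)w^2+\dots+\alpha_\nu(z)w^\nu. \tag{2.1}$$
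*Here the $\alpha_j$ are $\mathbb C^2$-valued Laurent polynomials, and $\det(\alpha_0',\alpha_2)\ne0$ for $|z|=1$.*

**Proposition 2.2.** *A folded CR-structure is a $C^\infty$-limit of CR-structures which have nonconstant CR-functions and embed into compact complex manifolds of dimension six.*

*Proof. Step 1: a complex collar.* By (2.1),
$$\mathrm{Jac}\,\Phi=w\,\big(2\det(\alpha_0',\alpha_2)+O(w)\big). \tag{2.2}$$
Choose neighborhoods $U_0\Subset U_1\Subset U_2$ of $L$ such that (2) holds near $\bar U_2$ and the second factor in (2.2) has no zeros on $\psi(\bar U_2)$. Let $\chi$ be a cut-off function supported in $U_2$ and equal to $1$ on $U_1$. On $Y=M\times(-\varepsilon,\varepsilon)$ put
$$\hat\psi=\psi+it\,T\psi,\qquad \hat F=\chi\cdot\Phi\circ\hat\psi+(1-\chi)(F+it\,TF),$$
where $\hat\psi$ is defined over $U_2$ only.

For $t=0$ we have $\hat F=F$ and $\partial_t\hat F=iTF$. The vector $iT\psi$ is transverse to the image of $\psi$, and off $L$ the vector $iTF$ is transverse to the image of $F$. So, for small $\varepsilon$, the map $\hat\psi$ is a local diffeomorphism over $U_1$, and $\hat F$ is one over $M\setminus U_0$.

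The complex structures pulled back by these two maps agree on the overlap, because $\hat F=\Phi\circ\hat\psi$ there. Thus $Y$ is a complex surface which induces the given structure on $M\times\{0\}$. The map $\hat F$ is holomorphic. Its critical set is the smooth curve $R=\{w=0\}$ over $U_1$, and $\det(\alpha_0',\alpha_2)\ne0$ on $R$.

Since the $\alpha_0$ are Laurent polynomials, there is a reduced polynomial $p\ne0$ on $\mathbb C^2$ vanishing on $\hat F(R)$. The set $\Sigma=\{p=0,\ dp=0\}$ is finite. The restrictions of $\hat F$ to $Y\setminus R$ and to $R$ are immersions, so the closed set $\hat F^{-1}(\Sigma)$ is countable. Hence $M_t=M\times\{t\}$ misses it for arbitrarily small $t$.

The structures of the $M_t$ converge to that of $M$ as $t\to0$, and $\hat F|_{M_t}$ is a nonconstant CR-map. Remove $\hat F^{-1}(\Sigma)$ from $Y$. It remains to embed a neighborhood of a compact subset of $Y$ into a compact complex manifold of dimension six.

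*Step 2: a double cover immersed into $\mathbb C^3$.* Let $\tilde Y$ be the normalization of
$$\{(y,u)\in Y\times\mathbb C:\ u^2=p(\hat F(y))\}.$$
The change of sign of $u$ defines an involution $\sigma$ with $\tilde Y/\sigma=Y$. We claim that $\tilde Y$ is smooth and that $\iota=(\hat F,u):\tilde Y\to\mathbb C^3$ is an immersion.

Over $Y\setminus R$ the map $\iota$ is a local isomorphism onto an open subset of the smooth part of the surface $\{u^2=p\}$.

At a point of $R$ we have $dp\neq0$ and $dp(\alpha_0')=0$, so $dp(\alpha_2)\ne0$. Thus locally $p\circ\hat F=w^2v^2$, with $v$ holomorphic and nowhere zero. There $\tilde Y$ is the disjoint union of the two graphs $u=\pm wv$. Along $R$ on these graphs, $\partial_z\iota=(\alpha_0',0)$ and $\partial_w\iota=(0,\pm v)$ are independent. This proves the claim.

The involution exchanges the two graphs, so all its fixed points lie over $Y\setminus R$. Near a fixed point it has the form $(z,u)\mapsto(z,-u)$.

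*Step 3: passing to the quotient.* Apply Corollary 1.3 to the preimage of the given compact set. After shrinking $Y$, we obtain an equivariant embedding of $\tilde Y$ into a compact complex sixfold $\tilde X$ with a holomorphic involution $\sigma$.

The fixed locus of $\sigma$ is a submanifold of $\tilde X$. Blow it up. The lifted involution has a smooth divisor as its fixed locus, so the quotient $X$ is a compact complex manifold of dimension six.

Near a fixed point in $\tilde Y$, averaging gives coordinates $(z_1,\dots,z_a,u_1,\dots,u_b)$ on $\tilde X$ in which $\sigma(z,u)=(z,-u)$ and $\tilde Y$ is the $(z_1,u_1)$-plane. Hence the strict transform of $\tilde Y$ is isomorphic to $\tilde Y$. Near its image, $X$ has the coordinates
$$z_1,\dots,z_a,\ u_1^2,\ u_2/u_1,\dots,u_b/u_1,$$
while $(z_1,u_1^2)$ are coordinates on $Y$. Away from the fixed points both quotient maps are unramified. So the induced map $Y=\tilde Y/\sigma\to X$ is a holomorphic embedding. q.e.d.

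## 3. Approximation by folded structures.

**Proposition 3.1.** *Every strongly pseudoconvex CR-structure $H$ on $M$ is a $C^\infty$-limit of folded structures.*

Fix $r\ge1$ and put $\nu=r+3$. We shall approximate $H$ in $C^r$. There is no integrability condition in dimension three, so we may first approximate $H$ by a real-analytic structure. We thus assume that $M$ has local CR-embeddings into $\mathbb C^2$.

Fix a metric on $M$, and metrics and unitary connections on all the bundles below. Let $Z$ denote a local unit section of $\bar H$, taken from a fixed finite collection. Put $\Theta=\bar H\oplus\mathbb CT$ and $\kappa=\bar H^*$. A smooth map $F=(f,g):M\to\mathbb C^2$ has the Jacobian
$$h_F=Zf\cdot Tg-Tf\cdot Zg,$$
which is a section of $\kappa$. Where $h_F\ne0$, the kernel of $dF:\mathbb CTM\to\mathbb C^2$ is spanned by $\bar Z+\mu_1Z+\mu_2T$. Cramer's rule gives
$$\mu_F:=(\mu_1,\mu_2)=e_F/h_F, \tag{3.1}$$
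where $e_F$ is bilinear in $(ZF,TF)$ and $\bar ZF$. We shall choose $F$ with $\mu_F$ small and take this kernel as the new CR-structure.

Our objects will depend on a large integer $k$. A family of sections is *moderate* if each of its $C^j$-norms is $O(k^A)$ for some $A=A(j)$. It is *negligible* if each $C^j$-norm is $O(k^{-A})$ for every $A$. The domains may depend on $k$. The product of a moderate and a negligible family is negligible. If $u$ is moderate and $|u|\ge k^{-A}$, then $1/u$ is moderate.

**Lemma 3.2.** *Let $\mathbb D$ be the unit polydisk in $\mathbb C^n$, $n\le k^A$. Let $\ell_x:\mathbb C^n\to\mathbb C^2$, $x\in M$, be linear maps. Suppose that each $\ell_x(\mathbb D)$ contains the ball of radius $k^{-A}$ about $0$, and that $x\mapsto|\ell_x(a)|$ is $k^A$-Lipschitz for each $a\in\mathbb D$. Then, for some $B=B(A)$, a uniformly distributed $a\in\mathbb D$ satisfies*
$$\min_x|\ell_x(a)|\ge k^{-B}$$
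*with probability tending to $1$ as $k\to\infty$.*

*Proof.* For each $x$, some $2\times2$ minor of $\ell_x$ has modulus at least $k^{-2A}n^{-2}\ge k^{-4A}$. Fix all coordinates of $a$ except the two which belong to this minor. We find that $|\ell_x(a)|\le2\eta$ has probability $O(k^{8A}\eta^4)$.

There is an $\eta k^{-A}$-dense subset of $M$ with $O(k^{3A}\eta^{-3})$ points. If $|\ell_x(a)|<\eta$ somewhere, then $|\ell_x(a)|\le2\eta$ at a point of this subset. This has probability $O(k^{11A}\eta)$. Take $\eta=k^{-11A-1}$. q.e.d.

*Proof of Proposition 3.1. Step 1: almost CR-functions.* By compactness there are $\rho,c>0$ with the following property. On the ball of radius $2\rho$ about any $p\in M$ there are a CR-embedding $\zeta$ into $\mathbb C^2$, taken from a finite list, and a CR-function $\varphi_p$ such that
$$\varphi_p(p)=0,\qquad \mathrm{Re}\,\varphi_p(x)\le-c\,\mathrm{dist}(x,p)^2 .$$
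Indeed, take for $\varphi_p$ the Levi polynomial at $\zeta(p)$ of a strictly plurisubharmonic defining function. All derivatives of $\varphi_p$ are bounded uniformly in $p$.

Let $\chi_p$ be cut-off functions with uniformly bounded derivatives, supported in these balls and equal to $1$ on the balls of radius $\rho$. Let $\Pi_k\subset M$ be a $1/k$-dense set with $O(k^3)$ points. For $a=(a_{p,\beta})$ in the unit polydisk put
$$u_a=\sum_{p\in\Pi_k}\ \sum_{|\beta|\le2}a_{p,\beta}\,\chi_p\,\zeta^\beta e^{k\varphi_p}.$$
Uniformly in $a$, the functions $u_a$ are moderate and $\bar Zu_a$ is negligible. The second statement holds because $|e^{k\varphi_p}|\le e^{-c\rho^2k}$ on the support of $d\chi_p$.

Given $x\in M$, take $p\in\Pi_k$ within distance $1/k$ of $x$. Then $|e^{k\varphi_p(x)}|$ is bounded away from zero. For a linear form $\lambda$ of norm one, the functions
$$u^{(j)}=\chi_p\cdot\big(\lambda(\zeta-\zeta(x))\big)^je^{k\varphi_p},\qquad j=1,2,$$
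are of the form $u_a$ with bounded coefficients. For sections $W,W'$ of $\Theta$ we have, at $x$,
$$Wu^{(1)}=\lambda(W\zeta)e^{k\varphi_p},\qquad du^{(2)}=0,\qquad WW'u^{(2)}=2\lambda(W\zeta)\lambda(W'\zeta)e^{k\varphi_p}. \tag{3.2}$$
The map $d\zeta:\Theta_x\to\mathbb C^2$ is an isomorphism with uniformly bounded inverse. So for given $W,W'$ we can choose $\lambda$ with $|\lambda(W\zeta)|\ge c'|W|$ and $|\lambda(W'\zeta)|\ge c'|W'|$ at $x$, where $c'>0$ is fixed.

*Step 2: a generic map.* By (3.2), Lemma 3.2 applies to $\ell_x(a)=(Zu_a,Tu_a)(x)$. We obtain $f=u_a$ such that the field
$$V=Tf\cdot Z-Zf\cdot T$$
satisfies $|V|\ge k^{-B_0}$ for some $B_0$. Note that $Vf=0$ and $h_{(f,g)}=-Vg$.

Keep $f$ fixed. For $W=Z$ and for $W=V$ consider
$$\ell_x(a)=\big(h_{(f,u_a)},\ \nabla_Wh_{(f,u_a)}\big)(x).$$
On a suitable $u^{(1)}$ the first component has modulus at least a constant times $k^{-B_0}$, and the second is polynomially bounded. On a suitable $u^{(2)}$ the first component vanishes, and the second has modulus at least a constant times $k^{-2B_0}$.

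So Lemma 3.2 applies to both families. We obtain $g$ such that $F=(f,g)$ is moderate, $\bar ZF$ is negligible, and $h=h_F$ satisfies, for some $B$,
$$|h|+|\nabla_Zh|\ge k^{-B},\qquad |h|+|\nabla_Vh|\ge k^{-B}\quad\text{on }M. \tag{3.3}$$

Commuting $\bar Z$ with $Z$ and $T$ shows that $\bar Z$ acts on $(Zf,Tf)$ and on $(Zg,Tg)$ by one fixed matrix, up to negligible terms. Hence
$$\nabla_{\bar Z}h=\theta h+\text{negligible}, \tag{3.4}$$
where $\theta$ does not depend on $k$.

Put $L=\{h=0\}$ and $d=\min(1,\mathrm{dist}(\cdot,L))$. On $U=\{|h|<k^{-B-1}\}$, by (3.3) and (3.4), the real linear map $\nabla h:\xi\to\kappa$ has an inverse of norm $O(k^B)$. So $L$ is a finite, possibly empty, union of disjoint smooth circles.

Follow the vector field $v$ tangent to $\xi$ with $\nabla_vh=-h$. Along it $|h|$ decays like $e^{-t}$. The trajectory of a point $x\in U$ therefore converges to $L$ and has length $O(k^B|h(x)|)$. Consequently, for some $A$,
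$$|h|\ge k^{-A}d\quad\text{on }M. \tag{3.5}$$

*Step 3: correction along $L$.* The quotient (3.1) may be unbounded near $L$. To remove this defect, consider on $U$ the moderate section of $\bar\kappa$
$$s=\bar h-\frac{\nabla_V\bar h}{\nabla_Vh}\,h .$$
On $L$ we have $s=0$ and $\nabla_Vs=0$. By (3.4), $\nabla_{\bar Z}s$ differs there from $\overline{\nabla_Zh}$ by a negligible term. Hence $|\nabla_{\bar Z}s|\ge k^{-B}/2$ on a tube $U'=\{d<k^{-A_1}\}\subset U$, if $A_1$ is large.

By (3.5) there is a moderate function $\chi$, supported in $U'$ and equal to $1$ near $L$. One can take $\chi=\chi_0(k^{A_2}|h|^2)$, with a fixed cut-off function $\chi_0$ and large $A_2$.

On $U'$ put $D=(\nabla_{\bar Z}s)^{-1}\nabla_{\bar Z}$. This operator takes sections of $\bar\kappa^{j}$ to sections of $\bar\kappa^{j-1}$. It satisfies the Leibniz rule, and $Ds=1$. For any smooth function $u$ define
$$u^\sharp=u+\chi\sum_{j=1}^\nu\frac{(-s)^j}{j!}D^ju .$$
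Near $L$ the sum telescopes under $D$, giving $Du^\sharp=(-s)^\nu D^{\nu+1}u/\nu!$. Thus
$$\bar Zu^\sharp=O(d^\nu),\qquad u^\sharp|_L=u|_L,\qquad Vu^\sharp|_L=Vu|_L . \tag{3.6}$$
Here and below $O(d^\nu)$ means that all derivatives of order less than $\nu$ vanish on $L$.

Since $DF$ is negligible, so is $F^\sharp-F$. On $L$ we have $VF^\sharp=VF=0$, and hence $h_{F^\sharp}=0$. So $h_{F^\sharp}-h$ is negligible and vanishes on $L$. For large $k$, (3.5) and (3.3) give $|h_{F^\sharp}|\ge k^{-A}d/2$ on $M$ and $\nabla_Vh_{F^\sharp}\neq0$ on $L$.

The derivatives of order $j\le r$ of $1/h_{F^\sharp}$ are therefore bounded by $k^{A_3}d^{-j-1}$. The numerator $e_{F^\sharp}$ in (3.1) is negligible and is $O(d^\nu)$. By Taylor's formula, its derivatives of order $i\le r$ are bounded by a fixed constant times $\|e_{F^\sharp}\|_{C^{r+1}}d^{r+1-i}$. We conclude that
$$\|\mu_{F^\sharp}\|_{C^r(M\setminus L)}\to0\qquad\text{as }k\to\infty. \tag{3.7}$$

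Now fix $k$ for which this norm is as small as we wish, and write $F$ for $F^\sharp$. We keep $L$, $V$, $h$, $s$ and the operation $\sharp$.

*Step 4: the normal form.* Let $C$ be a component of $L$. Choose $Z$ on a whole neighborhood of $C$, and a real vector field $\tau$ near $C$ which is tangent to $C$ and nonzero. Along $C$ we have
$$\nabla_\tau h=0\ne\nabla_Vh,\qquad \nabla_\tau s=\nabla_Vs=0\ne\nabla_{\bar Z}s .$$
So $\tau,V,\bar Z$ is a frame of $\mathbb CTM$ along $C$.

Choose smooth functions $z,w$ near $C$ such that $z$ maps $C$ diffeomorphically onto the unit circle, and $w=0$, $Vz=0$, $Vw=1$ on $C$. Replace them by $z^\sharp,w^\sharp$. By (3.6) these conditions persist, and $\psi=(z,w)$ satisfies $\bar Z\psi=O(d^\nu)$.

Along $C$ the kernel of $d\psi$ is $H$, which contains no nonzero real vector. Hence $\psi$ embeds a neighborhood of $C$ into $\mathbb C^*\times\mathbb C$. Let $W$ be the section of $\Theta$ near $C$ with $Wz=0$ and $Ww=1$. Then $W=V$ on $C$.

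Regard $W^jF/j!$, restricted to $C$, as a function on the unit circle, $0\le j\le\nu$. Approximate it in $C^\infty$ by a Laurent polynomial $\alpha_j$. Since $WF=0$ on $C$, we take $\alpha_1=0$. Define $\Phi$ by (2.1) and put $G=\Phi\circ\psi-F$. Then $\bar ZG=O(d^\nu)$, and the restrictions $W^jG|_C$, $j\le\nu$, tend to zero in $C^\infty(C)$ as the approximation improves.

Every differential operator of order at most $\nu$ near $C$ is a combination, with smooth coefficients, of the operators $\tau^aW^b\bar Z^c$ with $a+b+c\le\nu$. Those with $c\ge1$ annihilate $G$ along $C$. It follows that the $\nu$-jet of $G$ along $C$ tends to zero in $C^\infty(C)$.

In tubular coordinates about $C$, let $G_\nu$ be the Taylor polynomial of $G$ of degree $\nu$ in the normal variables. Then $G_\nu\to0$ in $C^\infty$, and $G-G_\nu=O(d^{\nu+1})$. Put
$$F'=F+\chi_1G_\nu+\chi_\eta(G-G_\nu).$$
Here $\chi_1$ is a fixed cut-off function equal to $1$ near $C$, and $\chi_\eta$ is its rescaling to a tube of width $\eta$. For fixed $\Phi$, the last term tends to zero in $C^\nu$ as $\eta\to0$.

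Doing this for every component of $L$, we obtain maps $F'$ converging to $F$ in $C^\nu$. Near each component, $F'=\Phi\circ\psi$. In particular $\bar ZF'=O(d^\nu)$, and $VF'=0$ on $L$.

So $h_{F'}$ vanishes on $L$ and converges to $h_F$ in $C^{\nu-1}$. When $F'$ is close to $F$, it follows that $|h_{F'}|\ge c''d$ with a fixed $c''>0$, and that $\nabla_Vh_{F'}\ne0$ on $L$. Near $C$ we have $h_{F'}=(\mathrm{Jac}\,\Phi\circ\psi)\,h_\psi$. By (2.2), the last condition means that $\det(\alpha_0',\alpha_2)\ne0$ for $|z|=1$.

Finally,
$$\mu_{F'}-\mu_F=\frac{e_{F'}h_F-e_Fh_{F'}}{h_Fh_{F'}} .$$
The numerator is $O(d^\nu)$ and tends to zero in $C^{\nu-1}=C^{r+2}$. So its derivatives of order $i\le r$ are bounded by $o(1)\,d^{r+2-i}$. The derivatives of order $j\le r$ of $1/(h_Fh_{F'})$ are bounded by a fixed constant times $d^{-j-2}$. Hence $\mu_{F'}\to\mu_F$ in $C^r(M\setminus L)$.

Define $H'=\ker dF'$ on $M\setminus L$, and $H'=\ker d\psi$ in a neighborhood of $L$ where $F'=\Phi\circ\psi$. On the overlap both kernels are lines and one contains the other. So $H'$ is a smooth line bundle on $M$.

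By (3.7) and the last estimate, $H'$ is as close to $H$ in $C^r$ as we wish. In particular it is a strongly pseudoconvex CR-structure, and $F'$ is an immersion off $L$. The maps $F'$ and $\psi$ are CR for $H'$ by definition. Thus $H'$ is folded. q.e.d.

*Proof of part (a) of the Theorem and of the Corollary.* By Propositions 3.1 and 2.2, $H$ is a $C^\infty$-limit of structures $H_j'$ which have nonconstant CR-functions and embed into compact complex manifolds of dimension six.

Their contact distributions $\xi_j$ converge to $\xi$. Apply Moser's proof of Gray's stability theorem to the segments joining the corresponding contact forms. It gives diffeomorphisms $\phi_j\to\mathrm{id}$ in $C^\infty$ taking $\xi$ to $\xi_j$. The structures $H_j=\phi_j^*H_j'$ have the required properties.

For the Corollary, choose a complex structure on the given contact distribution, compatible with its orientation, and apply the Theorem. q.e.d.

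## 4. Open questions.

The dimension six came from the immersion of the double cover $\tilde Y$ into $\mathbb C^3$. For the Rossi spheres a threefold was enough.

**Question 1.** *Does part (a) of the Theorem hold with compact complex threefolds in place of sixfolds?*

Real-analytic structures have no local obstruction to embedding, but our proof perturbs them as well.

**Question 2.** *Is there a compact real-analytic strongly pseudoconvex CR-manifold of dimension three which embeds into no compact complex manifold?*

Our ambient manifold depends on $M$ and on the accuracy of the approximation.

**Question 3.** *Is there one compact complex manifold which contains every closed cooriented contact three-manifold as a strongly pseudoconvex contour?*
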